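\documentclass[11pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ba}{\mathbf a}
\newcommand{\bh}{\mathbf h}
\newcommand{\bs}{\mathbf s}
\newcommand{\bu}{\mathbf u}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}[1]{\langle #1\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\dist}{dist}
\title{Counting Rational Points on Cayley's Cubic Surface\\
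for Every Big Line Bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $Y$ be the minimal resolution of the split Cayley cubic surface over
$\Q$. For every big line bundle $L$ on $Y$, we show that the number of
rational points of $L$-height at most $B$, outside the negative curves and
one explicit thin set, is
\[
 B^{a(L)}P_L(\log B)+O(B^{a(L)-\delta}),\qquad \deg P_L=b(L)-1.
\]
This is the conjecture of Batyrev, Manin and Tschinkel, with a power saving.
We find exactly those $L$ for which the thin set changes the power of the
logarithm. We also continue the seven-variable height zeta function past the
whole boundary of its tube of convergence, and prove Peyre's multi-height
formula uniformly in the nef cone. Nine conic bundles treat all rays of that
cone but one. On the last ray we use Poisson summation and the large sieve.
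\end{abstract}

\section{Introduction}

Let $S\subset\mathbb P^3_\Q$ be the Cayley cubic surface
\[
 x_2x_3x_4+x_1x_3x_4+x_1x_2x_4+x_1x_2x_3=0,
\]
and let $U$ be the complement of its nine lines. Throughout,
$\{i,j,k,l\}=\{1,2,3,4\}$. The substitution $t_i=1/x_i$ identifies the
minimal resolution $Y$ with the blowup of the plane $\sum t_i=0$ at the six
points $t_k=t_l=0$. Denote the exceptional curves by $E_{ij}$, and the strict
transforms of $t_i=0$ and $t_i+t_j=0$ by $D_i$ and $G_{ij}=G_{kl}$. The $D_i$
are the $(-2)$-curves above the nodes. These thirteen curves generate the
effective cone $\Eff(Y)$ \cite[Theorem~3.10]{DJT}. Put $K=K_Y$.

For the standard height $H$ on $\mathbb P^3$, Heath-Brown \cite{HB03} showed
that
\begin{equation}\label{HB}
 N_U(B):=\#\{x\in U(\Q):H(x)\le B\}\asymp B(\log B)^6 .
\end{equation}
Zhao \cite{Zhao} recently obtained
$N_U(B)\sim c_{\rm Peyre}B(\log B)^6$, with the constant of \cite{Pey95}.

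Zhao's theorem is the anticanonical case of a conjecture \cite{BM,BT98} about
all polarizations. Let $\mathfrak a=\operatorname{Hom}(\Pic Y,\R)$, and let
$\cC\subset\mathfrak a$ be the dual of $\Eff(Y)$, that is, the nef cone. For a
big class $L\in\Pic(Y)_\R$ put
\[
 a=\min\{t:tL+K\in\Eff(Y)\},\quad \Delta=aL+K,\quad
 \cF_L=\cC\cap\Delta^\perp,\quad b=\dim\cF_L .
\]
The expected order of growth is $B^a(\log B)^{b-1}$. Harmonic analysis gives
results for all big classes on varieties with a large group action, such as
toric varieties \cite{BT96} and compactifications of vector groups \cite{CLT}.
The automorphism group of $Y$ is finite. For conic bundle surfaces, Frei and
Loughran \cite{FL} treat certain classes formed by adding a multiple of a fibre
to $-K$, where the count is a convergent sum over the fibres. Peyre
\cite[Question~4.8]{Pey21} asks for the joint distribution of all the heights;
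see \cite{Bon,DTB} for toric varieties. Arbitrary anticanonical metrics have
been handled by the torsor method in degree five \cite{BDW}.

To state our results, give a basis of $\Pic Y$ smooth metrics at infinity and
the model metrics of the blowup $\mathcal Y/\Z$ at the primes. This defines a
logarithmic multi-height $\bh:Y(\Q)\to\mathfrak a$. Call a function on
$Y(\mathbb A_\Q)$ \emph{admissible} if it is a finite sum of products of a
Lipschitz function of the real component and a locally constant function of the
finite component. An \emph{admissible height} is
$H_L=\exp(\pr{L,\bh}+g)$ with $g$ real and admissible; $H$ is an example.
Haar measures on rational subspaces and quotients of $\mathfrak a$ are
normalized by their integral lattices. Finally set
\[
 \cZ=\{x\in U(\Q):x_1x_2x_3x_4\text{ is a square}\},\qquad
 V=U(\Q)\setminus\cZ .
\]

\begin{theorem}\label{main}
Let $L$ be big and $H_L$ admissible. There are $\delta>0$ and a polynomial
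$P_L$ of degree exactly $b-1$ such that
\[
 \#\{x\in V:H_L(x)\le B\}=B^aP_L(\log B)+O(B^{a-\delta}).
\]
If $\Delta$ is rigid and does not contain all four $D_i$, the leading
coefficient is
\[
 \frac{a^{b-1}}{(b-1)!}\,\tau_{aL}(Y(\mathbb A_\Q))
 \int_{\cF_L}e^{\pr{K,v}}\,dv,
\]
where $\tau_{aL}$ is the Batyrev--Tschinkel measure \eqref{tamagawa}. If
$\Delta$ is not rigid, the leading coefficient is the sum of the leading
constants of those conics in the adjoint fibration which meet $V$. These two
cases include every big and nef $L$.
\end{theorem}

Formula \eqref{leading} gives the leading coefficient for every big $L$.
The next theorem restores the thin set.

\begin{theorem}\label{closed}
Under the same hypotheses there are $\delta>0$ and a polynomial $P_L^*$ with
\[
 \#\{x\in U(\Q):H_L(x)\le B\}=B^aP_L^*(\log B)+O(B^{a-\delta}).
\]
Its degree is $b-1$ unless $\Delta=\sum c_iD_i$ with all four $c_i>0$. In that
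case $b=3$, but every nonempty Zariski open subset of $U$ contains
$\asymp B^a(\log B)^3$ points of height at most $B$. For $L=-K$ the leading
coefficient of $P^*_L$ is Peyre's constant.
\end{theorem}

In particular, the case $H_L=H$ sharpens \cite[Theorem~1.1]{Zhao} by a power
saving. The exceptional case includes the heights
\[
 H(x)^{1+\theta}H(x_1^{-1}:\dots:x_4^{-1})^{-\theta}\qquad(\theta>0),
\]
for which $a=1$ and $\Delta=\frac\theta2\sum D_i$. The set $\cZ$ comes from a
double cover of $S$ by the sextic del Pezzo surface. Gao
\cite[Section~5.1]{Gao} uses this cover to produce a dense exceptional set on a
nonsplit form of $S$. The extra logarithm is already visible in
\cite[Lemma~4]{HB03}.

\begin{theorem}\label{multi}
There is an absolute $\delta>0$ such that the following hold for every
admissible function $\psi$.
\begin{enumerate}
\item[(i)] Let $Z(\bs)=\sum_{x\in V}\psi(x)e^{-\pr{\bs,\bh(x)}}$, and let $r$
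run over generators of the edges of $\cC$. Then $Z(\bs)\prod_r\pr{\bs+K,r}$
extends holomorphically to the tube $\dist(\Re\bs+K,\Eff(Y))<\delta$, with
polynomial growth in $\Im\bs$.
\item[(ii)] For a fixed polytope $\Omega\subset\mathfrak a$, uniformly for
$\ba\in\cC$,
\[
 \sum_{\substack{x\in V\\ \bh(x)\in\ba+\Omega}}\psi(x)
 =e^{-\pr{K,\ba}}\left\{\int\psi\,d\tau_{-K}\int_\Omega e^{-\pr{K,v}}dv
 +O\bigl(e^{-\delta\dist(\ba,\partial\cC)}\bigr)\right\}.
\]
\end{enumerate}
\end{theorem}

Thus the multi-height formula holds as soon as the distance to the boundary
tends to infinity, however slowly. We do not compute the exponents $\delta$.

In \cite{Zhao}, neighbourhoods of $\partial\cC$ and of several interior
hyperplanes are discarded. We cannot do this, since for $\Delta\ne0$ the whole
main term comes from a face of $\cC$. We prove instead an asymptotic formula
near every ray of the closed cone, keeping the small torsor coordinates fixed.

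Three ingredients come from \cite{Zhao}: the lattice count with a reciprocal
shortest vector as error, the character expansion of its main term, and Poisson
summation on the torsor lattice. We bound the shortest vectors by viewing them
as rational points of smaller height and applying \eqref{HB}; compare the use of
small points on conics in \cite{HBL}. With all nine conic bundles this leaves a
single ray. There the dual sum is a weighted count of complete graphs on four
vertices, and cancellation along one edge suffices, as for quasirandom graphs
\cite{CGW}.

Section~\ref{s2} states the local formula and divides the cone.
Sections~\ref{s3} and~\ref{s4} treat the fibres and the bases of the conic
bundles, and Section~\ref{s5} the remaining ray. Section~\ref{s6} concerns the
thin set and Section~\ref{s7} the constant. The theorems are deduced in
Section~\ref{s8}.

\section{Torsor coordinates and parameter ranges}\label{s2}

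\subsection{Notation and torsor identities}

Put $t_i=y_iz_{jk}z_{jl}z_{kl}$, where $z_{ij}=z_{ji}$. Let $\cT$ be the open
subscheme of the hypersurface $\sum t_i=0$ in $\mathbb A^{10}_\Z$ given by
\begin{equation}\label{cop}
 (z_e,z_f)=1\ \ (e\ne f),\qquad (y_i,z_{ij})=1,\qquad (y_i,y_j)=1 .
\end{equation}
These conditions say that $t$ is primitive and that $z_{ij}$ generates
$(t_k,t_l)$. So $\pi:\cT\to\mathcal Y$ is the universal torsor
(\cite[Section~2]{HB03}, \cite[Example~14]{DT}). Each rational point has $2^7$
integral lifts, and $x_i=y_jy_ky_lz_{ij}z_{ik}z_{il}$. There are regular
functions $q_{ij}=q_{ji}=-q_{kl}$ on $\cT$ with
\begin{align}
 z_{ij}q_{ij}&=z_{ik}z_{il}y_j+z_{jk}z_{jl}y_i,\label{R1}\\
 q_{ij}q_{ik}&=z_{il}^2y_jy_k-z_{jk}^2y_iy_l.\label{R2}
\end{align}
The thirteen coordinates $y_i,z_{ij},q_{1j}$ cut out $D_i,E_{ij},G_{1j}$. We
also write them as $\eta=(\eta_D)$. They are all nonzero exactly above $U$.

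An element $\ba\in\mathfrak a$ acts on $\cT(\R)$ by $\eta\mapsto e^\ba\eta$,
which multiplies $\eta_D$ by its \emph{scale} $X_D=e^{\pr{D,\ba}}$. Scales are
also denoted by the capitals $Y_i,Z_{ij},Q_{ij}$. In
Sections~\ref{s2}--\ref{s6} we put
\[
 B=e^{-\pr{K,\ba}}=Q_{12}Q_{13}Q_{14},\qquad P_y=Y_1Y_2Y_3Y_4 .
\]
The metrics give a smooth proper map $\bh_\infty:\cT(\R)\to\mathfrak a$ with
$\bh_\infty(e^\ba\eta)=\bh_\infty(\eta)+\ba$, which equals $\bh\circ\pi$ on
$\cT(\Z)$. The form $\varpi=d^6z\,d^4y/d(\sum t_i)$ generates the canonical
sheaf of $\cT$ and has degree $-K$.

\subsection{The local asymptotic formula}

Fix a nonzero $\ba_0$ in the relative interior of a face $\cF$ of $\cC$. Let
$\Sigma$ be the set of the thirteen curves with $\pr{D,\ba_0}=0$. We call
$\eta_D$ \emph{small} if $D\in\Sigma$, and \emph{large} otherwise.

For $\xi\in(\Z\setminus0)^\Sigma$ let $\cT_\xi$ be the slice
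$\eta_\Sigma=\xi$, and let $\mu_{\xi,v}$ be the measure
$|\varpi/d\eta_\Sigma|_v$ on $\cT_\xi(\R)$ or $\cT_\xi(\Z_p)$. If $\Sigma$
consists of the eight vertical curves of a conic bundle, we use instead the
fibre form in \eqref{forms}. Put
\[
 \mu_\Sigma=\sum_\xi\beta\prod_v\mu_{\xi,v},
\]
with the primes in increasing order. If all $y_i$ are small, we omit the $\xi$
for which $y_1y_2y_3y_4$ is a square. The factor $\beta$ is $1$, except that
\[
 \beta=1+\prod_v(y_1y_2y_3y_4,q_{12})_v
 \quad\text{if }\Sigma=\{D_1,D_2,D_3,D_4\}.
\]
By \eqref{R2} and Hilbert reciprocity, any $q_{ij}$ gives the same product of
Hilbert symbols.

\begin{proposition}\label{local}
There are $\delta>0$ and a conic neighbourhood of $\ba_0$, depending only on
$\ba_0$, in which
\[
 \sum_{\eta\in\cT(\Z),\ \pi(\eta)\in V}\omega(\eta)\Phi(e^{-\ba}\eta)
 =\int\omega(\eta)\Phi(e^{-\ba}\eta)\,d\mu_\Sigma
 +O(\|\Phi\|_{\rm Lip}B^{1-\delta}).
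\]
Here $\omega$ is a function on $\cT(\Z/M\Z)$ with $|\omega|\le1$, the modulus
$M$ is fixed, and $\Phi$ is Lipschitz and supported in a fixed compact subset
of $\cT(\R)$. If some $y_i$ is large, the corresponding sum over $\cZ$ is
$O(\|\Phi\|_\infty B^{1-\delta})$.
\end{proposition}

The proof occupies the rest of this section and
Sections~\ref{s3}--\ref{s5}. We shall apply the proposition to
\begin{equation}\label{f}
 f(\ba)=\sum_{x\in V}\psi(x)e^{\pr{K,\bh(x)}}\phi(\bh(x)-\ba),
\end{equation}
with $\psi$ admissible and $\phi$ Lipschitz of compact support. It gives
$f=f_\cF+O(B^{-\delta})$ near $\ba_0$, where
\begin{equation}\label{fF}
 f_\cF(\ba)=2^{-7}\int\psi(\pi\eta)\,e^{\pr{K,\bh_\infty(\eta)}}
 \phi(\bh_\infty(\eta)-\ba)\,d\mu_\Sigma .
\end{equation}
For $v$ in the span $\pr\cF$, the map $e^v$ preserves each real slice and
multiplies its measure by $e^{-\pr{K,v}}$. Hence $f_\cF$ is invariant under
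$\pr\cF$. Since $\log B\asymp|\ba|$ near $\cC$, the function $f$ is stable for
$(\cC,\cC)$ in the following sense.

\begin{definition}
Let $\cC_1\subseteq\cC_2$ be pointed polyhedral cones in a Euclidean space. A
continuous function $f$ is \emph{stable} for $(\cC_1,\cC_2)$ if it is supported
within bounded distance of $\cC_2$, and each $\ba_0\ne0$ has a conic
neighbourhood in which, for some $\delta>0$, the following holds. If
$\ba_0\notin\cC_1$, then $f(\ba)\ll e^{-\delta|\ba|}$. If $\ba_0$ is in the
relative interior of a face $\cF$ of $\cC_1$, then
\[
 f(\ba+v)-f(\ba)\ll e^{-\delta|\ba|}\qquad(v\in\pr\cF,\ |v|\le1).
\]
\end{definition}

\subsection{The nine conic bundles}

The six equations \eqref{R1} and the three equations \eqref{R2} have the shape
\begin{equation}\label{base}
 F_1-F_2=qq',\qquad F_1=u_1u_2u_3^\kappa,\quad F_2=u_4u_5u_6^\kappa .
\end{equation}
Each defines a conic bundle $(F_1:F_2):Y\to\mathbb P^1$. The eight coordinates
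in \eqref{base} are \emph{vertical}, and the other five are \emph{horizontal}.
We single out two horizontal coordinates $w,w'$.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|ccccc}
$\kappa$&$u_1,u_2,u_3$&$u_4,u_5,u_6$&$q,q'$&$w,w'$&other horizontal\\ \hline
$1$&$z_{ik},z_{il},y_j$&$z_{jk},z_{jl},-y_i$&$q_{ij},z_{ij}$&$y_k,y_l$
 &$z_{kl},q_{ik},q_{il}$\\
$2$&$y_j,y_k,z_{il}$&$y_i,y_l,z_{jk}$&$q_{ij},q_{ik}$&$z_{ik},z_{jl}$
 &$z_{ij},z_{kl},q_{il}$
\end{tabular}
\end{center}
With capitals for scales, set $\cN=U_1\cdots U_6$ and $\cA=WW'/Q$. Homogeneity
of \eqref{R1} and \eqref{R2} gives
\[
 \cN\cA=B,\qquad \cA=Y_kY_l/Q_{ij}\ \ (\kappa=1),\qquad
 \cA=Q_{il}/\sqrt{P_y}\ \ (\kappa=2).
\]

\begin{lemma}\label{cover}
At $\ba_0$, either $\cA>1$ for one of the nine bundles, or
\begin{equation}\label{sym}
 Y_i=Z_{ij}=B^{1/6},\qquad Q_{ij}=B^{1/3}\qquad\text{for all }i\ne j.
\end{equation}
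\end{lemma}

\begin{proof}
For each pairing $ij|kl$ we have
$(Y_kY_l/Q_{ij})(Y_iY_j/Q_{ij})(Q_{ij}/\sqrt{P_y})^2=1$. So if no $\cA$ exceeds
$1$, all nine equal $1$. Then every $Y_kY_l$ and every $Q_{ij}$ equals
$\sqrt{P_y}$, and \eqref{sym} follows from \eqref{R2}.
\end{proof}

\subsection{Conventions and sieve truncation}

Both sides of Proposition~\ref{local} vanish unless every $X_D\gg1$. Near
$\ba_0$ the large scales lie between $B^c$ and $B^{O(1)}$; the letter $c$
denotes positive constants. Let $\Theta\in[2,B]$ bound the small scales and all
moduli of periodic weights. Assume that the real weights are smooth, with
$k$-th derivatives $O_k(\Theta^k)$ in the coordinates $\eta_D/X_D$. We freely
replace $\Theta$ by a fixed power.

A relative error is \emph{negligible} if it is $O(\Theta^AB^{-\delta})$, with
$A$ and $\delta>0$ unaffected by shrinking the neighbourhood. A truncation at
level $R$ is \emph{harmless} if it replaces $\Theta$ by $\Theta R$ at a relative
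cost $O(\Theta^AB^\eps(R^{-c}+B^{-c}))$. If the truncated problem has negligible
error, then so does the original one, on taking $R$ to be a small power of $B$.
We may fix the small coordinates, since they take $\Theta^{O(1)}$ values.

It is enough to prove Proposition~\ref{local} for smooth $\Phi$ with negligible
error. Indeed, take $\Theta=B^{\delta/2A}$ and shrink the neighbourhood
accordingly. A Lipschitz $\Phi$ is within $O(\|\Phi\|_{\rm Lip}/\Theta)$ of its
mollification at scale $1/\Theta$. For a fixed smooth majorant of the support,
the sum is $O(B^{1+\eps})$ by \eqref{HB}, and hence so is the integral against
the positive measure $\mu_\Sigma$.

A \emph{sieve weight} on vectors of nonzero integers is a product
$\rho=\nu\prod_{p\nmid m}\rho_p$ of the following kind. The functions $\nu$ and
$\rho_p$ are $O(1)$ and have periods $m\le\Theta$ and $p$. We require
$\rho_p=1$ if $p$ divides no coordinate, and $\rho_p=1+O(1/p)$ unless $p$
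divides two coordinates from a prescribed set $I$. By default $I$ contains all
coordinates. For squarefree $d$ prime to $m$ put
$\sigma_d=\prod_{p\mid d}(\rho_p-1)$.

\begin{lemma}\label{sieve}
\textup{(i)} At a vector of size $B^{O(1)}$ one has
$\rho=\nu\sum_{d\le R}\sigma_d+O(B^\eps(R^{-1/2}+\mathbf 1_{\mathcal E}))$,
where $\mathcal E$ is the condition that two coordinates from $I$ have a common
divisor exceeding $R^c$.

\textup{(ii)} If the scales $N_i$ are large and $\Psi$ has bounded support and
Lipschitz norm $O(\Theta)$, then, up to a negligible error,
\[
 \frac1{\prod N_i}\sum_{\mathbf n}\rho(\mathbf n)\Psi\bigl((n_i/N_i)_i\bigr)
 =\operatorname{mean}(\nu)\prod_{p\nmid m}\operatorname{mean}(\rho_p)\int\Psi .
\]
\end{lemma}

\begin{proof}
Only $O(B^\eps)$ terms $\sigma_d$ are nonzero. Write $d=d_1d_2$, where $d_1$
collects the primes dividing two coordinates from $I$. Then
$\sigma_d\ll B^\eps/d_2$, and $d>R$ forces $d_1$ or $d_2$ to exceed $R^{1/2}$.
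This proves (i). In (ii), $\mathcal E$ holds for a proportion $O(R^{-c})$ of the
vectors, and $|\sigma_p|$ has mean $O(p^{-2})$. So truncation is harmless on
both sides. The remaining sums are Riemann sums over classes modulo $md$.
\end{proof}

\section{Shortest vectors and the count on the fibres}\label{s3}

We use two standard facts about a plane lattice with minimum $\lambda$. A fixed
disc about the origin contains $O(1+1/\det)$ primitive vectors. The sum over a
coset of a function $\Psi$ with fixed bounded support is
$\det^{-1}\int\Psi+O(\|\Psi\|_{C^1}(1+1/\lambda))$.

\subsection{The fibre lattices}

Fix one of the nine bundles. Let $\cB$ be the open part of \eqref{base} on which
the conditions \eqref{cop} between the $u_i$ hold. They include $(F_1,F_2)=1$,
so $qq'$ is prime to each $u_i$.

Take the equation \eqref{R1} with index $kl$ if $\kappa=1$, and the four with
indices $ij,kl,ik,jl$ if $\kappa=2$. These are linear in the horizontal $y$- and
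$z$-coordinates, and define a rank-two vector bundle over $\cB$ which contains
$\cT$ as an open subscheme. Where $q$ is invertible, $(w,w')$ are fibre
coordinates. Where all $u_i$ are invertible, so are $(w,z_{kl})$ and
$(w',z_{kl})$. Thus $dw\,dw'/q$ is a volume form on every fibre. Eliminating
$z_{ij},z_{kl}$ gives
\begin{equation}\label{forms}
 \varpi=\pm\frac{d^6u\,dq}{q}\wedge\frac{dw\,dw'}{q}.
\end{equation}

For $\kappa=2$, the coordinate $q_{il}$ is a quadratic form on the fibres. By
\eqref{R2} it is anisotropic over $\Q$ unless $y_1y_2y_3y_4$ is a square. All
other horizontal coordinates are linear, and are nonzero on every fibre in every
characteristic. This is clear for $w,w'$. By \eqref{R1} and \eqref{R2}, the
others equal $(\alpha w+\alpha'w')/q$ with coprime monomials $\alpha,\alpha'$,
and they take the values $\alpha,\alpha'$ on the regular sections
$(q,0),(0,q)$. Consequently, modulo $p$, the complement of $\cT$ in a fibre
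consists of the origin and at most four lines. It is just the origin when $p$
divides no vertical coordinate.

A \emph{base point} is a point $\bu=(u_1,\dots,u_6,q,q')\in\cB(\Z)$ with nonzero
coordinates such that $e^{-\ba}\bu$ lies under the fixed compact set supporting
$\Phi$. Let $\Lambda_\bu$ be its lattice. By compactness, the rescaled lattice
$e^{-\ba}\Lambda_\bu$ has determinant $\asymp1/\cA$. Denote its minimum by
$\lambda_\bu$. A linear horizontal coordinate $\eta_D$ maps $\Lambda_\bu$ onto
$\Z$, so its rescaled level lines are $\asymp1/X_D$ apart. Hence
\begin{equation}\label{step}
 \text{the rescaled generator of }\ker\eta_D\text{ has length }\asymp X_D/\cA .
\end{equation}

\begin{lemma}\label{crude}
There are $O(B^\eps\cN)$ base points, and each carries $O(1+\cA)$ points of
$\cT(\Z)$ in the support. If $\eta_D$ is large and vertical, then
$O(B^\eps\cN(R^{-1}+B^{-c}))$ base points have $|\eta_D|\le2X_D/R$.
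\end{lemma}

\begin{proof}
The $u_i$ determine $O(B^\eps)$ pairs $q,q'$, and points of $\cT(\Z)$ are
primitive in $\Lambda_\bu$. The last assertion is then clear if $\eta_D$ is some
$u_i$. Otherwise $F_1-F_2\ll QQ'/R$. Since $\max|F_i|\gg QQ'$ by compactness,
both $|F_i|$ are $\asymp QQ'$ once $R$ is large. Some $u_i$ is large, and the
other five confine it to $O(1)$ intervals of length $O(U_i/R)$.
\end{proof}

\begin{lemma}\label{thinsmall}
If some $y_i$ is large, the contribution of $\cZ$ is negligible.
\end{lemma}

\begin{proof}
Above $\cZ$ every $|y_i|$ is a square, by \eqref{cop}. Use a bundle with $\cA>1$
at $\ba_0$, or any bundle with $\kappa=2$ in the case \eqref{sym}. If
$\kappa=2$, only $O(B^\eps\cN P_y^{-1/2})$ base points occur, which suffices.

If $\kappa=1$, Lemma~\ref{crude} lets us assume $|q|\ge Q/\Theta$. Write
$y_k=\pm n^2$ and $y_l=\pm n'^2$. Equation \eqref{R1} gives a diagonal quadratic
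congruence modulo $q$ with unit coefficients. It puts the primitive vector
$(n,n')$ in one of $O(B^\eps)$ lattices of determinant $|q|$. Each fibre
therefore contributes
$\ll B^\eps(1+\sqrt{Y_kY_l}/|q|)\ll B^\eps\Theta\sqrt\cA$.
\end{proof}

\subsection{The average of the reciprocal minima}

For the rest of this section and in Section~\ref{s4}, assume $\cA>1$ at $\ba_0$.
Thus $\cA\ge B^c$ nearby. If $\kappa=2$, we omit the base points with
$y_1y_2y_3y_4$ a square. Their fibres make up $\cZ$.

\begin{lemma}\label{minima}
With $\eta_D$ running over the linear horizontal coordinates,
\[
 \sum_\bu\lambda_\bu^{-1}\ll B^{1+\eps}\Bigl(\cA^{-1/2}+\sum_DX_D^{-1}\Bigr).
\]
\end{lemma}

\begin{proof}
Choose a shortest vector in each lattice. Those on which some $\eta_D$ vanishes
give the second term, by \eqref{step} and Lemma~\ref{crude}. Any other shortest
vector has thirteen nonzero coordinates, and so defines a point of $U(\Q)$. Each
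monomial $x_i$ is quadratic in the horizontal variables. Hence this point has
height $O(\lambda_\bu^2B)$.

The point determines the reduced fraction $F_1/F_2$, and thus determines $\bu$
up to $O(B^\eps)$ choices. By \eqref{HB}, the number of such $\bu$ with
$\lambda_\bu\le t$ is $\ll B^\eps\min(\cN,t^2B)$. Dyadic summation bounds their
contribution by $B^\eps\sqrt{\cN B}=B^{1+\eps}\cA^{-1/2}$.
\end{proof}

\subsection{Reduction to the base}\label{reduction}

At most one horizontal coordinate is small. Indeed, the quadratic one has scale
$\cA\sqrt{P_y}$. For two linear ones, $d\eta_D\wedge d\eta_{D'}$ is the fibre
volume form times a nonzero homogeneous regular function. The degree of that
function is effective, so $X_DX_{D'}\ge\cA$ on $\cC$.

Suppose first that none is small. Split $\Lambda_\bu$ into classes modulo $M$.
At primes $p\nmid M$ dividing a vertical coordinate, remove the forbidden
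subspaces by inclusion--exclusion. This produces $O(B^\eps)$ sublattices. At the
other primes, impose primitivity by a M\"obius variable $d$. Since $\Phi$
vanishes near the zero section, only $d\ll1/\lambda_\bu$ occur. Each term has
error $O(\Theta(1+1/(d\lambda_\bu)))$. Completing the sum over $d$ costs
$O(B^\eps\cA\lambda_\bu)$, and $\cA\lambda_\bu\ll1/\lambda_\bu$ by Minkowski's
theorem. Only $O(1)$ primitive vectors have a zero coordinate. The fibre
therefore contributes
\begin{equation}\label{fibre}
 \cA\,\rho(\bu)\Psi(e^{-\ba}\bu)+O(\Theta B^\eps/\lambda_\bu).
\end{equation}
Here $\Psi$ is the integral of $\Phi$ along the fibre, and $\rho(\bu)$ is the
mean of $\omega\mathbf 1_\cT$ on $\Lambda_\bu\otimes\widehat\Z$. By
Lemma~\ref{minima} the total error is negligible.

Suppose next that $\eta_D$ is small and horizontal, and fix its nonzero value.
We then count in an arithmetic progression whose step is given by \eqref{step}.
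Coprimality is automatic at primes dividing neither $\eta_D$ nor a vertical
coordinate. At any other prime it excludes at most four classes or all of them.
Inclusion--exclusion gives \eqref{fibre} with $\cA/X_D$ in place of $\cA$, with
$\Psi$ and $\rho$ taken along the line, and with error $O(\Theta B^\eps)$. This
is again negligible in total, since $\cN=B/\cA$.

In both cases the main term is the integral over the adelic fibre. If all
vertical coordinates are small, this and Lemma~\ref{thinsmall} prove
Proposition~\ref{local}.

Otherwise we must sum the main terms over $\bu$. If $\kappa=2$ and some $y_i$ is
large, the $O(B^\eps\cN P_y^{-1/2})$ omitted base points may be restored. Fix the
small coordinates, and let $m$ be $8M$ times the absolute value of their
product. Extend $\rho$ by zero to all solutions of \eqref{base} with
\begin{equation}\label{unit}
 (F_1,F_2)=1 .
\end{equation}
By the description of the fibres modulo $p$, the function $\rho$ is a bounded
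constant times a sieve weight with $I=\{u_1,\dots,u_6\}$.

\section{The arithmetic main term on the base}\label{s4}

The form $d^6u\,dq/q$ is symmetric in $q,q'$ up to sign. We may thus assume
$Q\le Q'$, so that $q'$ is large. Extending $\rho$ by zero once more, we relax
\eqref{unit} to $(q,u_1\cdots u_6)=1$. Let $\mu'_v$ be the measure
$|du\,dq/q|_v$ on the real or $p$-adic integral solutions, with the
differentials of small coordinates omitted. By \eqref{forms}, the next result
proves Proposition~\ref{local} away from the ray \eqref{sym}.

\begin{proposition}\label{basesum}
With an error which is negligible relative to $\cN$,
\[
 \sum_\bu\rho(\bu)\Psi(e^{-\ba}\bu)
 =\int\rho(\bu)\Psi(e^{-\ba}\bu)\,\beta\prod_vd\mu'_v .
\]
\end{proposition}

\subsection{Reduction to a residue class}

Insert smooth cutoffs so that $|\eta_D|\ge X_D/R$ for each large vertical
coordinate. This is harmless for the sum by Lemma~\ref{crude}. The same argument
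with lengths in place of cardinalities applies to the real integral. Now $\Psi$
is a smooth function of the $u_i/U_i$ and $q/Q$, supported away from the
coordinate hyperplanes.

Next truncate $\rho$ by Lemma~\ref{sieve}(i). This is harmless for the sum,
because $\mathcal E$ involves only the $u_i$. For the integral, let $p\nmid m$.
If $q$ is small, $\mu'_p$ has mass $1$. If $q$ is large and $k$ of the $u_i$ are
large, one of them with exponent one in \eqref{base}, the mass is
\begin{equation}\label{mass}
 1-p^{-1}+p^{-1}(1-p^{-1})^{k-1}=1+O(p^{-2}).
\end{equation}
The only remaining case is $\kappa=2$ and $\Sigma=\{D_1,\dots,D_4\}$. There the
mass is
\begin{equation}\label{mass2}
 (1-p^{-1})\bigl(1+(1+\chi_*(p))p^{-1}\bigr),\qquad
 \chi_*=\Bigl(\frac{4y_1y_2y_3y_4}{\cdot}\Bigr),
\end{equation}
and $\chi_*$ is nonprincipal. In every case the product of the masses converges.
Divisibility of one coordinate by $p$ has measure $O(p^{-1})$, and of two $u_i$
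has measure $O(p^{-2})$. So $\int|\sigma_p|\,d\mu'_p\ll p^{-2}$, and the
truncation is harmless for the integral too.

After enlarging $m$, we may assume that $\rho$ is the indicator of a single
solution of \eqref{base} modulo $m$. If $q$ is small, the conditions on the
$u_i$ have period $m|q|$, and Lemma~\ref{sieve}(ii) finishes the proof.

Assume from now on that $q$ is large. Put $m'=(m,q^\infty)$, which depends only
on the class, and $n=|q|m'$. If $r'$ is the class of $q'$, we need
$F_1-F_2\equiv qr'\pmod{qm}$. Modulo $m/m'$ this follows from the classes of the
other variables. Modulo $n$ it reads
\begin{equation}\label{congr}
 F_1\equiv\gamma F_2\pmod n,\qquad\gamma=1+qr'',
\end{equation}
where $r''\equiv r'\overline{F_2}\pmod{m'}$ is fixed. Both $\gamma$ and the
$u_i$ are units modulo $n$.

\subsection{Character estimates}

Suppose that a variable with exponent one, say $u_1$, is large. Detect
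\eqref{congr} by $\varphi(n)^{-1}\sum_\chi\chi(F_1)\overline\chi(\gamma F_2)$.
The characters with conductor dividing $m$ are those induced from modulus $m'$.
On our class they contribute
\[
 \mathbf 1_{(q,u_1\cdots u_6)=1}\frac{\varphi(m')}{\varphi(n)}
 =\frac{\mathbf 1_{(q,u_1\cdots u_6)=1}}{|q|}
 \prod_{p\mid q,\ p\nmid m}(1-p^{-1})^{-1}.
\]
Apart from $1/|q|$, this is a sieve weight in $q$ and the large $u_i$. Its mean
at $p\nmid m$ is \eqref{mass}. The residue class has density $m^{-k-1}$, which
is its $\prod_{p\mid m}\mu'_p$-measure by Hensel's lemma. Thus
Lemma~\ref{sieve}(ii) gives the required main term.

For the other characters, separate the $u_i$ in $\Psi$ by Fourier inversion,
bounding the transform uniformly in $q$. This costs $\Theta^{O(1)}$, and the
estimates below are polynomial in the Fourier parameters. We must bound
\begin{equation}\label{charsum}
 \frac{\Theta^{O(1)}B^\eps}{Q}\sum_{q\ll Q}\sum_\chi
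 |S_1(\chi)S_2(\chi)S_3(\chi^\kappa)
 S_4(\overline\chi)S_5(\overline\chi)S_6(\overline\chi^{\,\kappa})|.
\end{equation}
Here $S_i(\chi)$ is a sum of $\chi(u_i)$ over a class modulo $m$, with a smooth
weight independent of $q$. It is a single term if $u_i$ is small. We use the
following two estimates, in which $\chi$ is primitive:
\begin{gather}
 \sum_{\operatorname{cond}\chi\le T}|L(\tfrac12+it,\chi)|^8
 \ll\bigl(T(1+|t|)\bigr)^{2+\eps},\label{eighth}\\
 \sum_{\substack{\operatorname{cond}\chi\le T\\ \chi\text{ real}}}
 \Bigl|\sum_{u\le N}c_u\chi(u)\Bigr|^2
 \ll(TN)^\eps N(T+N)\max|c_u|^2 .\label{quad}
\end{gather}
They are \cite[Theorem~7.34]{IK} and \cite[Corollary~3]{HB95}.

In $S_i(\chi)$, extract $(u_i,m)$ and expand the class in characters $\chi'$ of
modulus dividing $m$. If the conductor of $\chi$ does not divide $m$, no
$\chi\chi'$ is principal. Mellin inversion on $\Re s=\frac12$ and \eqref{eighth}
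then give
\[
 \sum_{q\ll Q}\ \sum_{\operatorname{cond}\chi\,\nmid\,m}|S_i(\chi)|^8
 \ll\Theta^{O(1)}B^\eps Q^2U_i^4 .
\]
Here we used that a primitive character of conductor $T$ arises at most
$\Theta^{O(1)}Q/T$ times. The map $\chi\mapsto\chi^2$ has fibres of size
$O(B^\eps)$. By H\"older's inequality, the characters with
$\operatorname{cond}\chi^\kappa\nmid m$ contribute
$\ll\Theta^{O(1)}B^\eps Q\sqrt\cN$ to \eqref{charsum}. If $\kappa=1$, then
$\cN=(QQ')^2$ and $Q/\sqrt\cN=1/Q'$. If $\kappa=2$, then $\cN=QQ'\sqrt{P_y}$ and
$Q/\sqrt\cN\le P_y^{-1/4}$. Both ratios are $O(B^{-c})$.

There remain, for $\kappa=2$, the characters with
$\operatorname{cond}\chi^2\mid m$ and $\operatorname{cond}\chi\nmid m$. Each is
induced by the product of a character modulo $2m$ and a Jacobi symbol
$(\cdot/d)$, with $d\mid q$ squarefree and prime to $m$. For $d\le U_1$, the
P\'olya--Vinogradov inequality gives $S_1\ll\Theta^{O(1)}B^\eps\sqrt{U_1}$. For
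$d>U_1$, fix $q/d$ and the character modulo $2m$. Then \eqref{quad} gives the
same bound on average over each dyadic range of $d$. Estimating the other sums
trivially, we get $\Theta^{O(1)}B^\eps\cN U_1^{-1/2}$, which is negligible.

\subsection{The quaternary case}

Finally let $\Sigma=\{D_1,\dots,D_4\}$. Equation \eqref{base} is
$\alpha u_3^2-\alpha'u_6^2=qq'$ with $\alpha\alpha'$ a nonsquare. Up to powers
of $\Theta$, both $U_3$ and $U_6$ equal $\sqrt{QQ'}\ge Q$.

For fixed $q$, the congruence \eqref{congr} splits into $O(B^\eps)$ lattice
conditions $u_3\equiv\theta u_6\pmod n$. At a nonzero lattice vector,
$\alpha u_3^2-\alpha'u_6^2$ is a nonzero multiple of $q$. So the minimum is at
least $\Theta^{-O(1)}\sqrt Q$. Count in these lattices, using M\"obius inversion
for $(u_6,q)=1$. The errors sum to $\Theta^{O(1)}B^\eps U_3\sqrt Q$, which is
negligible. The density of the counted pairs is $|q|^{-1}\varrho(q)g(q)$, where
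\[
 \varrho(q)=\prod_{p\mid q,\ p\nmid m}(1+\chi_*(p))(1-p^{-1}),
\]
and $g(q)\,dq$ is the image in the $q$-coordinate of $\prod_{p\mid m}\mu'_p$
restricted to our class. The function $g$ has period $2m$. This follows from
Hensel's lemma and the fact that squaring maps an odd class modulo $2^e$
uniformly onto a class modulo $2^{e+1}$, for $e\ge3$.

Write $q=\pm q_0q_1$ with $q_0\mid m^\infty$, $q_1>0$ and $(q_1,m)=1$. Expand
$g$ in characters $\chi(q_1)$ modulo $2m$. We have
\[
 \sum_{q_1}\varrho(q_1)\chi(q_1)q_1^{-s}=L(s,\chi)L(s,\chi\chi_*)G_\chi(s),
\]
with $G_\chi$ holomorphic and bounded for $\Re s\ge3/4$. The sum over $q_0$
converges absolutely there. Moving the contour to $\Re s=3/4$ leaves a
negligible error and the residues for the principal character and for $\chi_*$.
By \eqref{mass2}, the first residue is the integral against $\prod_v\mu'_v$.
Since $\varrho(q_1)\chi_*(q_1)=\varrho(q_1)$, the second is the same integral
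with the extra factor
\[
 \chi_*(q_1)=\prod_{v\mid m\infty}(\alpha\alpha',q)_v .
\]
The Hilbert symbols at the other primes are $1$ on the $p$-adic solutions. We
obtain exactly the factor $\beta$, and Proposition~\ref{basesum} is proved.\qed

\section{Poisson summation near the symmetric ray}\label{s5}

Let $\ba_0$ satisfy \eqref{sym}, so that $\Sigma$ is empty. Let $\Theta$ also
bound the ratios, in both directions, between the scales and their values in
\eqref{sym}. Put
\[
 Z=\max_eZ_e,\qquad J=Z_{ij}Z_{ik}Z_{il}/Y_i .
\]
The number $J$ is independent of $i$. Up to powers of $\Theta$ we have
$Z=B^{1/6}$ and $J=B^{1/3}$.

By Lemma~\ref{thinsmall} we may include $\cZ$. Every coordinate is vertical for
some bundle, and every $\cA$ is $1$ up to powers of $\Theta$. So
Lemma~\ref{crude} lets us assume that $|\eta_D|\ge X_D/\Theta$ on the support,
for all thirteen coordinates.

\subsection{Relaxing the conditions on the $y_i$}

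Consider tuples satisfying only the first two conditions in \eqref{cop}. Let $G$
be the greatest common divisor of the monomials $x_i$, and $g$ that of the
$t_i$. Every prime dividing two of the $y_i$ divides $G$. A prime dividing
$z_{ij}$ does not divide $t_i$, so $g$ divides each $y_i$, and $g^3\mid G$.

The tuple defines a point of $U(\Q)$ of height $O(B/G)$. This point and $g$
determine $t$ up to sign, and hence the tuple up to $O(B^\eps)$ choices. By
\eqref{HB}, the number of tuples with $G>R$ is
\[
 \ll B^{1+\eps}\sum_g\max(R,g^3)^{-1}\ll B^{1+\eps}R^{-2/3}.
\]
Locally, the conditions $(y_i,y_j)=1$ fail on a set of measure $O(p^{-2})$. It
is therefore harmless to truncate their M\"obius expansion. We now count the
relaxed tuples with a bounded weight $\nu(z,y)$ of period $m\le\Theta$.

\subsection{The dual sum}

Fix pairwise coprime $z_e$, and put $\gamma_i=y_i/(z_{ij}z_{ik}z_{il})$. The
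torsor equation is $\sum\gamma_i=0$. By partial fractions its integral solutions
are given by
\[
 \gamma_i=\sum_{j\ne i}\frac{n_{ij}}{z_{ij}},\qquad n_{ji}=-n_{ij}\in\Z .
\]
Each $n_e$ is determined modulo $z_e$, and $(y_i,z_{ij})=1$ becomes
$(n_{ij},z_{ij})=1$. The $y_i$ are polynomials in $z,n$, so $\nu$ is a function
of $(z,n)$ with period $m$. As the $n_e$ run modulo $mz_e$, each class of
$(\gamma_1,\gamma_2,\gamma_3)$ modulo $m\Z^3$ occurs $m^3$ times.

Write the real weight as $\Psi((z_e/Z_e)_e,J\gamma)$, and let $\widehat\Psi$ be
its Fourier transform in the second variable. Poisson summation over $m\Z^3$
turns the count into
\begin{equation}\label{poisson}
 J^{-3}\sum_{z\text{ pairwise coprime}}\ \sum_{h\in\Z^3}
 \widehat\Psi\Bigl((z_e/Z_e)_e,\frac h{mJ}\Bigr)T(z,h).
\end{equation}
Here $h_4=0$, $h_{ij}=h_i-h_j$ for $i<j$, and
\[
 T(z,h)=m^{-6}\sum_{\substack{n_e\bmod mz_e\\(n_e,z_e)=1}}
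 \nu(z,n)\exp\Bigl(2\pi i\sum_e\frac{n_eh_e}{mz_e}\Bigr).
\]

For $h=0$, the quotient $T(z,0)/\prod|z_e|$ is the finite local density of the
$y$-variables, and $J^{-3}\widehat\Psi\prod|z_e|$ is their real Leray integral.
The former, together with pairwise coprimality, is a sieve weight in $z$. Thus
Lemma~\ref{sieve}(ii) gives the main term of Proposition~\ref{local}.

\subsection{The nonzero frequencies}

By rapid decay we may assume $|h_i|\le J_1=\Theta^{O(1)}B^\eps J$. After fixing
the $n_e$ modulo $m$, the sum $T$ factors into sums
\[
 c_z(h)=\sum_{\substack{n\bmod mz,\ n\equiv r\ (m)\\(n,z)=1}}
 \exp\Bigl(\frac{2\pi inh}{mz}\Bigr).
\]
M\"obius inversion gives $c_z(h)\ll B^\eps(z,h)$. Consequently, for $h\ne0$,
\begin{equation}\label{ram}
 \sum_{0<|z|\ll Z,\ d\mid z}|c_z(h)|\ll B^\eps Z\,\frac{(d,h)}d ,
\end{equation}
while $\sum_{0<|z|\ll Z}|c_z(0)|\ll Z^2$.

Suppose $h\ne0$ but $h_1,\dots,h_4$ are not distinct. There are $O(J_1^2)$ such
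frequencies with exactly one $h_e=0$, and $O(J_1)$ with two or three. They
contribute
\[
 \ll B^\eps J^{-3}Z^6(J_1^2Z+J_1Z^3)\ll\Theta^{O(1)}B^{5/6+\eps}.
\]

Now let all $h_e$ be nonzero. By \eqref{ram}, these terms total
$\Theta^{O(1)}B^{1+\eps}$ in absolute value, even without pairwise coprimality.
Two distinct forms $h_e,h_f$ belong to a basis of the integral linear forms, and
$(d,h)$ has mean $O(B^\eps)$ over $0<|h|\le2J_1$. So the terms with
$(z_e,z_f)>R^c$ total $\Theta^{O(1)}B^{1+\eps}\sum_{d>R^c}d^{-2}$. By
Lemma~\ref{sieve}(i), it is harmless to replace pairwise coprimality by periodic
conditions.

Split the $z_e$ into residue classes and separate the variables in
$\widehat\Psi$ by Fourier inversion. At a cost $\Theta^{O(1)}$ we reach sums
\begin{equation}\label{graph}
 J^{-3}\sum_{|h_1|,|h_2|,|h_3|\le J_1}\ \prod_{i=1}^3\alpha_i(h_i)
 \prod_eC_e(h_e),\qquad
 C_e(h)=\mathbf 1_{h\ne0}\sum_{0<|z|\ll Z}\alpha_e(z)c_z(h),
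\end{equation}
with all coefficients $\alpha$ bounded. By \eqref{ram}, $C_e\ll B^\eps Z$.

For $z$ of a given sign, the fractions $n/(mz)$ in $C_{12}$ are distinct modulo
$1$, because $(n,z)=1$. They are spaced by $\gg1/(mZ^2)$. The large sieve
inequality and Cauchy--Schwarz give, for any sequences $A_1,A_2$,
\[
 \sum_{|h_1|,|h_2|\le J_1}A_1(h_1)A_2(h_2)C_{12}(h_1-h_2)
 \ll(J_1+mZ^2)\|A_1\|_2\|A_2\|_2 .
\]
The omitted diagonal is covered, as it is $O(Z^2\|A_1\|_2\|A_2\|_2)$. For fixed
$h_3$ take $A_i=\alpha_iC_{i3}C_{i4}$, so that
$\|A_1\|_2\|A_2\|_2\ll B^\eps J_1Z^4$. Then \eqref{graph} is
\[
 \ll B^\eps J^{-3}J_1^2Z^5(J_1+mZ^2)\ll\Theta^{O(1)}B^{5/6+\eps}.
\]
This is negligible. In view of Lemma~\ref{cover}, Proposition~\ref{local} is
proved.\qed

\section{The contribution of the thin set}\label{s6}

Let $X$ be the split sextic del Pezzo surface with torus
$\lambda_1\lambda_2\lambda_3=1$. Index the coordinates of $\mathbb P^3$ by the
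four $2$-torsion points $\epsilon$ of the torus, and put
$x_\epsilon=\prod_j(1+\epsilon_j\lambda_j)$. Then
\[
 \sum_\epsilon x_\epsilon^{-1}=0,\qquad
 \prod_\epsilon x_\epsilon=\prod_j(1-\lambda_j^2)^2 .
\]
This presents $S$ as the quotient of $X$ by inversion, which changes the sign of
$\prod(1-\lambda_j^2)$. So the rational torus points with all
$\lambda_j\ne\pm1$ map two-to-one onto $\cZ$. Blowing up the four points
$\epsilon$ gives a double cover $\varsigma:\widetilde Y\to Y$, with
$\varsigma^*D_i=2\widetilde D_i$ and with $\varsigma^*K$ the pullback of $K_X$.
Each $G_{ij}$ pulls back to two opposite sides of the toric hexagon.

Use toric torsor coordinates $r_1,\dots,r_6$, with cyclically nonadjacent ones
coprime:
\[
 \lambda_1=\frac{r_1r_2}{r_4r_5},\qquad\lambda_2=\frac{r_3r_4}{r_6r_1},\qquad
 \lambda_3=\frac{r_5r_6}{r_2r_3}.
\]
Let $n_\epsilon(r)$ be the greatest common divisor of the numerators of the
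three differences $\lambda_j-\epsilon_j$. It is prime to every $r_j$. Choose a
multi-height $\widetilde\bh$ on $\widetilde Y$, smooth at infinity, which on
$\Pic X$ is pulled back from the toric model, and whose finite parts on the
$\widetilde D_i$ are the $\log n_\epsilon$. Then
$\bh\circ\varsigma-\varsigma_*\widetilde\bh$ is admissible on $\widetilde Y$.

Define $\widetilde f$ as in \eqref{f}, summing over the points above $\cZ$ and
using $\widetilde\bh$ and $\varsigma^*K$. Let $\cC_2$ be the cone on which all
components of the preimages of the thirteen curves are nonnegative. Let $\cC_1$
be its face on which the $\widetilde D_i$ vanish. This face is the nef cone of
$X$, of dimension four.

\begin{proposition}\label{thin}
The function $\widetilde f$ is stable for $(\cC_1,\cC_2)$. If $\psi>0$ and
$\phi\ge0$ is nonzero, then $\widetilde f(\ba+tv)$ has a positive limit as
$t\to\infty$, for $v$ in the relative interior of $\cC_1$ and $\ba$ in some
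nonempty open set.
\end{proposition}

\begin{proof}
Heights attached to effective divisors are bounded below off their supports.
This gives the support condition. On a ray of $\cC_2\setminus\cC_1$ some $y_i$
is large, and the last assertion of Proposition~\ref{local} applies.

Near a ray of $\cC_1$, let $R_j$ be the scale of $r_j$, so that
$\prod R_j=B$. Fix the small $r_j$ and the values $n_\epsilon\ll\Theta$. The
real weight is supported at distance $\gg1/\Theta$ from the four points. It is a
Lipschitz function of the $r_j/R_j$, of norm $\Theta^{O(1)}$. The finite part of
$\psi$ depends only on $r$ modulo a fixed multiple of $\prod n_\epsilon$.

Detect $n_\epsilon(r)=n_\epsilon$ by M\"obius inversion, truncated at $R$. To
bound the error, suppose by symmetry that $R_3R_6\ge B^{1/3}$, and fix
$r_1,r_2,r_4,r_5$. Then $n_\epsilon(r)$ divides the nonzero integer
$r_1r_2-\epsilon_1r_4r_5$. Each of its $O(B^\eps)$ possible values $n$ puts the
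primitive vector $(r_3,r_6)$ in a lattice of determinant $n$. So
$O(B^\eps(B^{2/3}+B/R))$ points have $n_\epsilon(r)>R$, and the truncation is
harmless. The condition $\lambda_j=\pm1$ forces four of the $r$-coordinates to
be $\pm1$. It therefore excludes either a whole slice or a negligible set.

Lemma~\ref{sieve}(ii) now evaluates each slice as a constant times an integral
over the large $r_j$. The constant is independent of $\ba$ once $R$ is fixed.
The integral is invariant under the span of the face, as in \eqref{fF}. Using
the same $R$ at $\ba$ and $\ba+v$ proves stability.

In the relative interior of $\cC_1$ all $r_j$ are large. As $R\to\infty$ the
constants tend to products of local densities, with factors $1+O(p^{-2})$. These
are nonnegative, and positive whenever the $n_\epsilon$ come from a point above
$\cZ$. The last assertion follows.
\end{proof}

\section{The limiting measure and the leading constant}\label{s7}

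Replacing $H_L$ by $H_L^a$, assume $a=1$. Put $\cF=\cF_L$, and let $\Sigma$ be
its set of small curves. Then $\Delta=\sum_{D\in\Sigma}c_DD$ with all $c_D>0$.
In \eqref{fF} take $\psi=e^{-g}$, and take $\phi\ge0$ with
$\int\phi(v)e^{\pr{\Delta,v}}dv=1$. Define
\[
 I_L=\int_{\mathfrak a/\pr\cF}f_\cF(\ba)e^{-\pr{\Delta,\ba}}\,d\ba .
\]
In Section~\ref{s8} we show that $I_L$ is finite and that the coefficient of
$B(\log B)^{b-1}$ is
\begin{equation}\label{leading}
 \frac{I_L}{(b-1)!}\int_\cF e^{\pr{K,v}}\,dv .
\end{equation}

We have $I_L>0$. Indeed, take $\eta\in\cT(\Z)$ above a point of $V$. Its slice
is smooth over $\Q$ at $\eta$, so has positive measure near $\eta$ at each
place. The product of the local masses converges to a nonzero number by
Sections~\ref{s3} and~\ref{s4}. Finally, $\beta>0$ near $\eta$ by reciprocity.

\subsection{The rigid case}

Identify $\mathfrak a$ with $\Pic(Y)_\R$ by the intersection form. If $\cF$
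contains a big class, the Hodge index theorem shows that $\Sigma$ is negative
definite. Then $\Delta$ is rigid and $|\Sigma|=7-b$.

Suppose also that $\Sigma$ omits some $D_i$. Then $\Sigma$ spans a primitive
sublattice of $\Pic Y$. To see this, successively contract the $(-1)$-curves in
$\Sigma$. At most three disjoint $(-2)$-curves remain. If the lattice were not
primitive, half the sum of $k$ of them would be integral, with $1\le k\le3$.
That class has square $-k/2$. But it is orthogonal to the canonical class, so
its square is an even integer, a contradiction.

Let $\tau_v$ be Peyre's local measures, and $s_D$ the canonical section of
$\mathcal O(D)$. The measure of \cite{BT98} is
\begin{equation}\label{tamagawa}
 \tau_L=e^{-g}\,\tau_{\Delta,\infty}\prod_p(1-p^{-1})^b\tau_{\Delta,p},\qquad
 \tau_{\Delta,v}=\prod_{D\in\Sigma}\|s_D\|_v^{c_D}\,\tau_v .
\end{equation}
Trivializing the torsor locally, as in \cite{Sal}, gives
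\begin{equation}\label{push}
 \pi_*\bigl(|\varpi|_p\text{ on }\cT(\Z_p)\bigr)=(1-p^{-1})^7\tau_p,\qquad
 (\pi,\bh_\infty)_*|\varpi|_\infty=2^7e^{-\pr{K,v}}\tau_\infty\,dv .
\end{equation}

By linearity we may compute $I_L$ for $\psi=\prod\psi_v$. In the real integral
over $\cT_\xi$, substitute $\eta=e^\ba\eta'$. By primitivity,
$d\ba=\prod_{D\in\Sigma}d\eta'_D/|\eta'_D|$. Summing over the signs of $\xi$ and
using \eqref{push}, the real factor, including $2^{-7}$, becomes
\[
 \prod_{D\in\Sigma}|\xi_D|^{-1-c_D}\int\psi_\infty\,d\tau_{\Delta,\infty}.
\]
Primitivity also makes $\mathbb G_m^7(\Z_p)\to(\Z_p^\times)^\Sigma$ surjective.
So $\int\psi_p\,d\mu_{\xi,p}$ depends only on the valuations of $\xi$. The sum
over $|\xi|$ is thus an Euler product, with factors
\[
 (1-p^{-1})^{-|\Sigma|}\int_{\cT(\Z_p)}\psi_p
 \prod_{D\in\Sigma}|\eta_D|_p^{c_D}\,|\varpi|_p
 =(1-p^{-1})^b\int\psi_p\,d\tau_{\Delta,p}.
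\]
Hence $I_L=\tau_L(Y(\mathbb A_\Q))$. For empty $\Sigma$ the same computation
gives, for arbitrary $\psi$ and $\phi$, and with $g=0$ in $\tau_{-K}$,
\begin{equation}\label{interior}
 f_\cC=\int\psi\,d\tau_{-K}\int\phi .
\end{equation}

\subsection{The other faces}

If $\cF$ contains no big class, it is a ray spanned by the fibre class of a conic
bundle. That bundle is the adjoint fibration, and $\Delta$ is not rigid. The
fibres are residual to a line of $S$, so the bundle is one of our nine. Each
$\xi$ lies over a single conic. Restricting Section~\ref{s3} to the $\xi$ over
one conic, and applying Section~\ref{s8}, identifies their share of
\eqref{leading} with the leading constant of that conic. All terms are
nonnegative, so \eqref{leading} is the sum of these constants.

The face $\cC_0=\{Y_1=\dots=Y_4=1\}$ of $\cC$ is simplicial with coordinates
$\log Q_{1j}$, since $Z_{il}^2=Q_{ij}Q_{ik}$ on it. So a rigid $\Delta$
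containing all four $D_i$ contains at most one further curve, a $G_{ij}$, which
is disjoint from them. Then $L\cdot D_i=-2c_{D_i}<0$. This proves the last
sentence of Theorem~\ref{main}.

\section{Assembly over the nef cone}\label{s8}

\subsection{Stable functions}

\begin{lemma}\label{cone}
Let $f$ be stable for $(\cC_1,\cC_2)$. For some $\delta>0$ the following hold.
\begin{enumerate}
\item[(i)] $f(\ba)\ll e^{-\delta\dist(\ba,\cC_1)}$.
\item[(ii)] For $v$ in the relative interior of a face $\cF$ of $\cC_1$, the
limit $f_\cF(\ba)=\lim_{t\to\infty}f(\ba+tv)$ exists, is independent of $v$,
and is invariant under $\pr\cF$. If $\cC_1$ has full dimension, then
$f(\ba)-f_{\cC_1}\ll e^{-\delta\dist(\ba,\partial\cC_1)}$ on $\cC_1$.
\item[(iii)] Put $\nabla_vf(\ba)=f(\ba)-f(\ba-v)$, and let $r$ run over unit
generators of the edges of $\cC_1$. Then
$(\prod_r\nabla_{tr})f(\ba)\ll e^{-\delta|\ba|}$ uniformly for $0<t\le1$.
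\item[(iv)] Let $\Delta$ and $L$ be linear forms, with $\Delta\ge0$ and $L>0$ on
$\cC_2\setminus0$. Put $\cF=\cC_1\cap\Delta^\perp$. As $\sigma\to0^+$,
\[
 \sigma^{\dim\cF}\int f(\ba)e^{-\pr{\Delta+\sigma L,\ba}}d\ba\longrightarrow
 \int_\cF e^{-\pr{L,v}}dv\int f_\cF(\ba)e^{-\pr{\Delta,\ba}}d\ba,
\]
where the last integral is taken modulo $\pr\cF$ and converges absolutely.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover the unit sphere by finitely many of the given neighbourhoods, with unit
centres $\ba_0$. Take them so narrow that $|\ba-\ba_0|\le|\ba|-\frac12$ in each,
outside a fixed ball. Starting from $\ba$, repeatedly subtract the centre of a
neighbourhood containing the current point. Stop on entering the ball, or when
the centre is outside $\cC_1$. The distance to $\cC_1$ never decreases, so all
points visited have norm at least $\dist(\ba,\cC_1)$. The changes in $f$ are
bounded by a geometric series, and the final value obeys the same bound. This
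proves (i).

The limit in (ii) exists by summing increments. Two directions $v,v'$ give the
same limit, because $\ba+tv$ and $\ba+tv'$ are joined by $O(t)$ steps, each
costing $O(e^{-ct})$. Invariance is immediate. If $\cC_1$ has full dimension, it
follows that $f=f_{\cC_1}+O(e^{-\delta|\ba|})$ near each interior ray. In a
narrow neighbourhood of a boundary ray, the nearest facet contains that ray.
Subtracting the centre then leaves $\dist(\ba,\partial\cC_1)$ unchanged. If this
distance is large, the descent cannot enter the ball, so it reaches a
neighbourhood of an interior ray. This proves (ii).

Every nonzero face of $\cC_1$ contains an edge. So near any ray of $\cC_1$, one
of the commuting operators $\nabla_{tr}$ gives exponential decay. Near the other
rays $f$ itself decays. Compactness gives (iii).

For (iv), write $\ba=v/\sigma+v'$ with $v\in\pr\cF$ and $v'\perp\pr\cF$. Since
the cones are polyhedral,
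$\dist(\ba,\cF)\ll\dist(\ba,\cC_1)+|\pr{\Delta,\ba}|$. On the support of $f$ we
have $\pr{\Delta,\ba}\ge-O(1)$ and $\pr{L,\ba}\ge c|\ba|-O(1)$. By (i), the
integrand is $O(e^{-c|v|-c|v'|})$. It tends to $0$ if $v\notin\cF$, and to
$f_\cF(v')e^{-\pr{\Delta,v'}-\pr{L,v}}$ if $v$ is in the relative interior of
$\cF$. Dominated convergence finishes the proof.
\end{proof}

For $f$ and $\widetilde f$, the neighbourhoods and exponents are independent of
$\psi$ and $\phi$. For fixed level and support, the implied constants are
proportional to $\|\psi\|_{\rm Lip}\|\phi\|_{\rm Lip}$. For $f$, the limits in
(ii) are the functions \eqref{fF}.

\subsection{Proof of Theorem~\ref{multi}}

Fix a smooth compactly supported $\phi_0\ge0$ with integral $1$. In \eqref{f}
take $\phi(v)=\phi_0(v)e^{-\pr{\bs+K,v}}$. For $\Re\bs+K$ in the interior of
$\Eff(Y)$ we have $Z(\bs)=\int f(\ba)e^{-\pr{\bs+K,\ba}}d\ba$. Therefore
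\[
 Z(\bs)\prod_r\bigl(1-e^{-t\pr{\bs+K,r}}\bigr)
 =\int\Bigl(\prod_r\nabla_{tr}\Bigr)f(\ba)\,e^{-\pr{\bs+K,\ba}}\,d\ba .
\]
By Lemma~\ref{cone}(iii) and the support condition, the right side is
holomorphic for $\dist(\Re\bs+K,\Eff(Y))<\delta$, with polynomial growth. Near a
given $\bs$ choose $t=c/(1+|\bs|)$. Each factor on the left is then
$t\pr{\bs+K,r}$ times a holomorphic function of size $\asymp1$. This proves (i).

For (ii) we may assume $\psi\ge0$. Bound $\mathbf 1_\Omega(v)e^{-\pr{K,v}}$ above
and below by functions $\phi$ of Lipschitz norm $O(R)$ whose integrals differ by
$O(1/R)$. Apply Lemma~\ref{cone}(ii) and \eqref{interior}, with
$R=e^{\delta\dist(\ba,\partial\cC)/2}$.\qed

\subsection{Proofs of Theorems~\ref{main} and~\ref{closed}}

Normalize $a=1$, and let $Z_L(s)=\sum_{x\in V}H_L(x)^{-s}$. The preceding
argument applies with $\bs=sL$ and $\psi=e^{-sg}$. This weight is entire in $s$,
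has fixed level, and has Lipschitz norm $O(1+|s|)$ in vertical strips. So $Z_L$
continues to $\Re s>1-\delta$ with polynomial growth. Its poles lie among the
finitely many real numbers $-\pr{K,r}/\pr{L,r}\le1$. After decreasing $\delta$,
only $s=1$ remains.

The weights converge in Lipschitz norm as $s\to1$, and $L=-K$ on $\cF_L$.
Lemma~\ref{cone}(iv) gives
\[
 \lim_{\sigma\to0^+}\sigma^bZ_L(1+\sigma)=I_L\int_{\cF_L}e^{\pr{K,v}}dv,
\]
which is finite and positive. The pole therefore has order exactly $b$.

Bound the indicator of $H_L\le B$ above and below by smooth functions of
$H_L/B$, with transition width $B^{-\theta}$. Mellin inversion and a contour
shift give
\[
 \#\{x\in V:H_L(x)\le B\}
 =\operatorname*{Res}_{s=1}\frac{Z_L(s)B^s}{s}
 +O\bigl(B^{1-\theta+\eps}+B^{1-\delta/2+A\theta}\bigr).
\]
Choose $\theta>0$ small. This proves \eqref{leading} and, with
Section~\ref{s7}, Theorem~\ref{main}. Undoing the normalization introduces the
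factor $a^{b-1}$.

Now apply the same argument to $\widetilde f$. The class $L$ is a positive
combination of all thirteen curves, and the components of their preimages span
$\Pic(\widetilde Y)_\R$. Thus $\varsigma^*L>0$ and $\varsigma^*\Delta\ge0$ on
$\cC_2\setminus0$. By Proposition~\ref{thin}, the count on $\cZ$ is
$B\widetilde P(\log B)+O(B^{1-\delta})$, with
\[
 \deg\widetilde P<\widetilde b
 :=\dim\bigl(\cC_1\cap(\varsigma^*\Delta)^\perp\bigr).
\]

The map $\varsigma_*$ sends $\cC_1$ onto $\cC_0$, the three scales $Q_{1j}$
being the products $R_1R_4$, $R_2R_5$, $R_3R_6$. It is injective above each
facet of $\cC_0$: for example, $R_1=R_4=1$ forces $R_2=R_5$ and $R_3=R_6$. So
$\widetilde b\le b$ if $\cF_L\not\supseteq\cC_0$. If $\cF_L\supseteq\cC_0$, then
$\widetilde b=4$, and $\deg\widetilde P=3$ by the positivity in
Proposition~\ref{thin}.

It follows that $\widetilde b>b$ exactly when $\cF_L=\cC_0$, that is, when
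$\Delta=\sum c_iD_i$ with all $c_i>0$. Both counts are nonnegative, so
$P_L^*=P_L+\widetilde P$ has the stated degree. For $L=-K$ we have
$\widetilde b=4<7=b$, and the leading coefficient is that of
Theorem~\ref{main}, which is Peyre's constant.

Finally, an irreducible curve $C$ meeting $U$ is nef and is not a line. Hence
$L\cdot C\ge-K\cdot C\ge2$, and $C$ has $O(B)$ rational points with $H_L\le B$.
Removing finitely many curves does not affect the order $B(\log B)^3$ in the
exceptional case. This completes the proof of Theorem~\ref{closed}.\qed

\end{document}
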